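\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

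\title{Gaussian free field fluctuations of the KPZ fixed point\\ under lower-tail conditioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cH(x,t)$ be the narrow-wedge KPZ fixed point. We determine its behavior at times $0<t<1$, given $\{\cH(0,1)\le -L\}$, as $L\to\infty$. The rescaled height has an explicit limit shape, which is quadratic in space inside a lens of width of order $\sqrt L$. In the lens the fluctuations have order $L^{-1/2}$. After multiplication by an explicit weight and an explicit change of coordinates, they converge, jointly in space and time, to the Gaussian free field on the upper half-plane. The proof uses no multi-time distribution formula. Each time slice is one curve of a tacnode process, and different times are linked by a wave equation with a unique continuation property.
\end{abstract}

\section{Introduction and main results}

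\subsection{The KPZ fixed point and lower-tail conditioning}

The KPZ fixed point of Matetski, Quastel, and Remenik \cite{MQR21} is the conjectured universal scaling limit of one-dimensional random growth. For the narrow-wedge initial profile it can be written as $\cH(x,t)=\mathcal L(0,0;x,t)$, where $\mathcal L$ is the directed landscape of Dauvergne, Ortmann, and Vir\'ag \cite{DOV22}. The height $\cH(0,1)$ follows the GUE Tracy--Widom law \cite{TW94}. It is natural to ask what the whole field looks like when this one height lies far in a tail.

For the upper tail there is now a detailed answer. Conditional limit shapes were found in \cite{GH22,DT24}. The fluctuations before, near, and after the conditioning point were identified in \cite{LW24}, \cite{LZ25}, and \cite{NZ26}, and exponential last-passage percolation was treated in \cite{BCT25,BT26}. Most recently, Liu, Liu, and Ying \cite{LLY26} found the joint space-time limit along the boundary of the affected region. These fluctuation results come from multipoint series formulas, in which the upper tail singles out a manageable family of terms.

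Much less is known about the lower tail, where all paths of the landscape must be short at once. Liu and Zhang \cite[Section~1.1]{LZ25} list the limit of $\cH$ given $\{\cH(0,1)\le-L\}$ as an open problem. For the KPZ equation with weak noise, which is a different regime, the most probable shape was predicted in \cite{KMS16} and established in \cite{LT22}. For last-passage percolation, lower-tail conditioning is known to delocalize the geodesic \cite{BGS19}. Conformal invariance has been predicted for exclusion processes forced to carry a large current \cite{KS17}, and limit shapes of the related five-vertex model were computed in \cite{dGKW21}. Gaussian free field limits were recently proved for the counting function of the unconditioned Airy line ensemble \cite{DFZ26}, which concerns a single KPZ time, and for the six-vertex model in the plane \cite{DKLM26}. We know of no earlier limit shape or fluctuation theorem for the KPZ fixed point under lower-tail conditioning.

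In this paper we obtain both. Write
\[
\prob_L=\prob(\,\cdot\mid \cH(0,1)\le -L),\qquad X=x/\sqrt L .
\]
For $t\in(0,1)$, define $s=s(t)\in(0,1)$, $\ell(t)$, and $R(t)$ by
\begin{equation}\label{eq:s}
3s^2-2s^3=t,\qquad \ell(t)=\bigl(2s(1-s)\bigr)^{3/2},\qquad R(t)=\sqrt{s/(1-s)}.
\end{equation}
The derivative $\ell'=(1-2s)/\sqrt{2s(1-s)}$ decreases from $+\infty$ to $-\infty$. We call the convex set
\[
\Omega=\{(X,t):0<t<1,\ |X|<\ell(t)\}
\]
the \emph{lens}. If $|X|>\ell(t)$, there is a unique $\sigma\in(0,t)$ with $|X|=\ell(\sigma)+(t-\sigma)\ell'(\sigma)$. Set
\begin{equation}\label{eq:shape}
\cF(X,t)=\begin{cases}
-s-\dfrac{(1-2s)X^2}{4s^2(1-s)^2},&|X|\le\ell(t),\\[8pt]
\cF(\ell(\sigma),\sigma)-(t-\sigma)\ell'(\sigma)^2,&|X|>\ell(t).
\end{cases}
\end{equation}
Outside the lens, $\cF$ solves the equation $\cF_t=\frac14\cF_X^2$ of unconditioned growth. Inside the lens it grows strictly more slowly.

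\begin{thm}[Limit shape]\label{thm:shape}
For all $\epsilon,k>0$, locally uniformly in $(X,t)\in\R\times(0,1)$,
\[
\prob_L\bigl(|L^{-1}\cH(\sqrt LX,t)-\cF(X,t)|>\epsilon\bigr)=O(L^{-k}),\qquad L^{-1}\E_L\cH(\sqrt LX,t)\to\cF(X,t).
\]
\end{thm}

For $(X,t)\in\Omega$ write $X=-\ell(t)\cos\theta$ with $\theta\in(0,\pi)$, and put
\begin{equation}\label{eq:field}
z(X,t)=R(t)e^{\ri\theta},\qquad
\Xi(X,t)=\frac{\sqrt L\,\sin\theta}{\pi\sqrt{2s(1-s)}}\Bigl(\cH(\sqrt LX,t)-\E_L\cH(\sqrt LX,t)\Bigr).
\end{equation}
The map $z$ is a diffeomorphism from $\Omega$ onto the upper half-plane $\HH$, and it sends time slices to semicircles. The Gaussian free field on $\HH$ with zero boundary values is the centered Gaussian field with covariance
\[
\sG(z,z')=\frac1{2\pi^2}\log\left|\frac{z-\bar z'}{z-z'}\right| .
\]
Our main result says that $\Xi$ converges to its pullback by $z$. Let $\Xi_t(f)=\int f(X)\Xi(X,t)\,\rd X$.

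\begin{thm}[Space-time fluctuations]\label{thm:main}
Let $t_1,\dots,t_m\in(0,1)$, and let $f_j$ be continuous with compact support in $(-\ell(t_j),\ell(t_j))$. As $L\to\infty$, the vector $(\Xi_{t_j}(f_j))_{j=1}^m$ under $\prob_L$ converges in law, and with all moments, to the centered Gaussian vector with covariances
\[
\iint f_i(X)f_j(X')\,\sG\bigl(z(X,t_i),z(X',t_j)\bigr)\,\rd X\,\rd X'.
\]
\end{thm}

\begin{rmk}
In the lens we also prove the pointwise bound $\Var_L\cH(\sqrt LX,t)=O(L^{-1}\log L)$; see Lemma~\ref{lm:rigid}. For comparison, the fluctuations before an upper-tail conditioning point have order $L^{1/4}$ \cite{LW24}. We do not identify the fluctuations on $\partial\Omega$ or outside $\Omega$, and we do not treat $t\ge1$.
\end{rmk}

\subsection{Proof strategy and organization}

Cut the landscape at time $t$. The conditioning then says that two independent Airy line ensembles, one of them upside down, do not meet. The resulting family of curves is the tacnode process of \cite{AFvM13,DKZ11,Joh13,FV12}, with overlap $L$. This description is implicit in the construction of that process. Section~\ref{sec:ensemble} collects its exact properties, including an identity for the evolution in $t$.

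In Section~\ref{sec:asymptotics} we find the asymptotics of the tacnode kernel for large overlap and prove Theorem~\ref{thm:shape}. We use the differential equations of the kernel and exclude unwanted solutions by crude bounds on the number of curves. Section~\ref{sec:fixed} proves Theorem~\ref{thm:main} for one time.

The tacnode kernel says nothing directly about two different times. However, above the height function, the counting function of the curves solves the wave equation $\partial_t\partial_Y+\frac14\partial_X^2=0$ up to a noise with deterministic variance. In Section~\ref{sec:wave} we construct solutions that reflect off the limit shape. Holmgren's theorem shows that their boundary data approximate every test function on the lens. In Section~\ref{sec:proof} this turns a space-time average of $\cH$ into a statistic at a single time, which completes the proof.

\medskip
\noindent\emph{Notation.} We set $N=L^{3/2}$, $x=\sqrt LX$, and $y=LY$. Probabilities and the norms $\|\cdot\|_k$ of random variables refer to $\prob_L$. An event is \emph{overwhelmingly likely} if its complement has probability $O(N^{-k})$ for every $k$. Estimates are for large $L$ and are locally uniform in $t$, $X$, and $Y$.

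\section{The conditioned line ensemble}\label{sec:ensemble}

Fix $t\in(0,1)$. Let $\mathcal A,\mathcal A'$ be independent parabolic Airy line ensembles, and for $j\ge1$ set
\[
u_{1-j}(x)=t^{1/3}\mathcal A_j(t^{-2/3}x),\qquad u_j(x)=-L-(1-t)^{1/3}\mathcal A'_j((1-t)^{-2/3}x).
\]
We couple them to the landscape so that $u_0=\cH(\cdot,t)$ and $u_1=-L-\mathcal L(\cdot,t;0,1)$, with $\mathcal A'$ independent of $\mathcal A$ and of the landscape before time $t$. By metric composition,
\[
\{\cH(0,1)\le-L\}=\{u_0\le u_1\text{ on }\R\}.
\]
Put $U_j(X)=u_j(\sqrt LX)/L$ and
\[
n^+(X,Y)=\#\{j\ge1:U_j(X)\le Y\},\qquad n^-(X,Y)=\#\{j\le0:U_j(X)>Y\},\qquad n=n^+-n^-.
\]
Under $\prob_L$, we have $n(X,Y)\ge j$ exactly when $U_j(X)\le Y$. Let $\xi=n-\E_Ln$ and $\xi_t(\psi)=\iint\xi\psi\,\rd X\rd Y$. Define $\xi^+_t$ from $n^+$ in the same way.

\subsection{Brownian approximation and concentration}

Take two independent families of $\lfloor M^3/t^2\rfloor$ and $\lfloor M^3/(1-t)^2\rfloor$ nonintersecting Brownian bridges of variance $2$ on $[-M,M]$. Each family starts and ends at one point. We place them so that at $x=0$ the upper edge of the first is at $0$ and the lower edge of the second is at $-L$. As $M\to\infty$ they converge locally uniformly to $(u_j)_{j\le0}$ and $(u_j)_{j\ge1}$ \cite{CH14}. The uniform envelope for the extreme curve in \cite[Section~4]{DOV22} shows that they are unlikely to meet far from the origin, uniformly in $M$. Since $\cH(0,1)$ has no atoms, the two families conditioned not to meet converge to $(u_j)_{j\in\mathbb Z}$ under $\prob_L$. We call this conditioned system the \emph{bridge model}.

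If its endpoints are slightly separated, the bridge model is a Gaussian measure conditioned on a convex set. Passing to the limit gives the following properties.
\begin{enumerate}[(P1)]
\item Linear functionals of $(u_j)$ have log-concave laws. In particular, their centered $L^k$ norms are at most $C_k$ times the length of any interval of probability at least $1/2$. The centered moments of $U_j(X)-U_j(X')$ are at most those of a Gaussian of variance $2|X-X'|/N$ \cite[Theorem~5.1]{BL76}.
\item The curves have the Brownian Gibbs property. By monotone coupling \cite[Lemmas~2.6 and~2.7]{CH14}, the family $(u_j)_{j\ge1}$ is stochastically larger than it is under $\prob$, and smaller than it is when $L=0$. The reflected statements hold for $(u_j)_{j\le0}$.
\end{enumerate}
For $L=0$ the conditioning has a fixed positive probability. So (P2) and the standard estimates for the Airy point process give
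\begin{equation}\label{eq:crude}
\|n^\pm\|_k\le C_kN,\qquad
Y^{3/2}-o(1)\le\frac{3\pi\sqrt{1-t}}{2N}\,\E_Ln(0,Y)\le(Y+1)^{3/2}+o(1)\quad(Y>0).
\end{equation}
Also, $U_0(X)\le-X^2/t+\epsilon$ and $U_1(X)\ge-1+X^2/(1-t)-\epsilon$ are overwhelmingly likely.

\begin{lm}\label{lm:poincare}
Let $k\ge2$. For $|j|\le N$ we have $\|U_j(X)-\E_LU_j(X)\|_k\le C_kN^{-1/2}$. For $\psi\in C_c(\R)$, with $C_k$ independent of $\psi$,
\begin{equation}\label{eq:poincare}
\Bigl\|\int\xi(X,Y)\psi(Y)\,\rd Y\Bigr\|_k^2\le C_k\Bigl\|\frac1N\sum_j\Bigl(1+\frac{|j|}N\Bigr)^{1/3}\psi(U_j(X))^2\Bigr\|_k .
\end{equation}
\end{lm}

\begin{proof}
It suffices to treat the upper family in the bridge model, uniformly in large $M$. The two families are the eigenvalues of Hermitian Brownian bridges $A,B$, conditioned on the convex event $\{\lambda_{\max}(A)\le\lambda_{\min}(B)\text{ on }[-M,M]\}$. By Pr\'ekopa's theorem, the probability of this event given $B(x)$ is log-concave in $B(x)$. It is also unitarily invariant. Hence $(u_j(x))_{j\ge1}$ has a GUE density times a log-concave function, and the Hessian of its potential is at least
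\[
H(v)=\sum_{i<j}\frac{2(v_i-v_j)^2}{(u_i-u_j)^2}+\frac{|v|^2}{M}.
\]

Split the indices into consecutive blocks $I_0,\dots,I_{m_*}$ of sizes $J_m\asymp2^mN$. Let $\Lambda=1+\max_mJ_m^{-2/3}(\max_{I_m}u_j-u_1)$. All moments of $\Lambda$ are bounded. Indeed, (P2) reduces this to the GUE, whose counting function is a sum of independent Bernoulli variables with mean within $O(1)$ of the semicircle value \cite{GT05}, and whose norm has Gaussian tails.

Let $A_m$ be the root mean square of $v$ on $I_m$, with $A_{m_*+1}=0$. For $m<m_*$ let $H_m$ be the part of $H$ with $i\in I_m$ and $j\in I_{m+1}$, and let $H_{m_*}=|v|^2/M$. Then $A_m\le A_{m+1}+C\Lambda J_m^{-1/3}H_m^{1/2}$. Iterating and applying Young's inequality gives
\[
\sum_j(j+N)^{-1/3}v_j^2\le C\sum_mJ_m^{2/3}A_m^2\le C\Lambda^2H(v).
\]
The Brascamp--Lieb inequality $\Var F\le\E\langle\nabla F,H^{-1}\nabla F\rangle$ \cite[Theorem~4.1]{BL76} therefore yields $\Var F\le C\E[\Lambda^2\Gamma]$, where $\Gamma=\sum_j(j+N)^{1/3}(\partial_jF)^2$. Applying this to powers of $F-\E F$ and using H\"older's inequality, we get $\|F-\E F\|_k^2\le C_k\|\Gamma\|_k$. Both claims follow, since $N^{1/3}/L^2=1/N$.
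\end{proof}

\subsection{The correlation kernel}

In this subsection we use the unscaled variables $p=(x,y)$, and write $p^*=(-x,y)$. Define
\[
\mathsf a_t(x,y)=t^{-1/3}e^{xy/t+2x^3/(3t^2)}\Ai\bigl(t^{-1/3}(y+x^2/t)\bigr),\qquad
\Phi_p(\lambda)=\begin{pmatrix}\mathsf a_t(x,\lambda+y)\\ \mathsf a_{1-t}(x,\lambda-y-L)\end{pmatrix}.
\]
Let $A$ be the operator on $L^2(0,\infty)$ with kernel $\Ai(\lambda+\mu-L)$. Put $\varsigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $J=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and $\bA=1+\varsigma A$. Ferrari and Vet\H o \cite{FV12} proved that the bridge model converges to the determinantal process with kernel
\begin{equation}\label{eq:kernel}
K(p,p')=\langle\Phi_p,\bA^{-1}\Phi_{p'^*}\rangle-\mathbf 1_{x>x'}\frac{e^{-(y-y')^2/(4(x-x'))}}{\sqrt{4\pi(x-x')}}.
\end{equation}
This is their Theorem~1.1, in the form reached in the proof of their Proposition~1.2, with $\sqrt\lambda=t/(1-t)$, $\tilde\sigma=-L$, $x=t^{2/3}\tau$, and $y=t^{1/3}(\xi+\sigma)$ in their notation. So $K$ is the kernel of $(u_j)$ under $\prob_L$.

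Let $q,q'$ be the values at $-L$ of the Hastings--McLeod function and its derivative. By \cite{DZ95},
\begin{equation}\label{eq:HM}
q=\sqrt{L/2}\,(1+O(L^{-3})),\qquad q'=O(L^{-1/2}).
\end{equation}
Define $P(p)=(\bA^{-1}\Phi_p)(0)\in\R^2$ and $Q(p)=P(p^*)$, and set
\[
\mathsf T=\begin{pmatrix}t&0\\0&1-t\end{pmatrix},\qquad
\mathsf N(x)=\begin{pmatrix}2x&-q\\q&-2x\end{pmatrix},\qquad
\cB(P,Q)=Q_{y'}^{\top}\mathsf TP-Q^{\top}\mathsf TP_y+Q^{\top}\mathsf N(x')P,
\]
where $P$ is evaluated at $p$ and $Q$ at $p'$. Identities of the following kind are due to Delvaux \cite{Del12}. We derive them in our normalization.

\begin{lm}\label{lm:ode}
We have
\begin{gather}
P_x=P_{yy},\qquad -\mathsf TP_{yy}+\mathsf N(x)P_y+\begin{pmatrix}q^2+y&-q'\\-q'&q^2-y-L\end{pmatrix}P=0,\label{eq:ode}\\
(\partial_y+\partial_{y'})K=-P^\top JQ,\qquad \bigl(y-y'+2(x-x')\partial_y\bigr)K=\cB(P,Q).\label{eq:CD}
\end{gather}
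The system \eqref{eq:ode} has a four-dimensional solution space. For any solution $\hat P$ and any reflected solution $\hat Q$, the value of $\cB(\hat P,\hat Q)$ at $p=p'$ does not depend on $p$.
\end{lm}

\begin{proof}
Write $D=\partial_\lambda$, $\chi=\Ai(\cdot-L)$, and $\Pi=\bA^{-1}\Phi_p$. Let $\mathcal M=-t\partial_y^2+2x\partial_y+y$ and $B=\operatorname{diag}(\lambda,D^2-\lambda+L)$. The Airy equation gives $\Phi_x=\Phi_{yy}$, $\Phi_y=JD\Phi$, and $\mathcal M\Phi=-B\Phi$. Together with integration by parts, it also gives
\[
(DA+AD)f=-\chi f(0),\qquad (D^2A-AD^2)f=\chi f'(0)-\chi'f(0),\qquad D^2A=(\lambda-L)A+A\lambda .
\]
From \cite{TW94} we use $q=((1-A^2)^{-1}\chi)(0)$ and $q'+qu=((1-A^2)^{-1}\chi')(0)$, where $u=\langle\chi,(1-A^2)^{-1}\chi\rangle$.

Commuting $JD$ through $\bA$ gives
\begin{equation}\label{eq:Piy}
\Pi_y=JD\Pi+\bA^{-1}\varsigma\chi JP,\qquad\text{hence}\qquad D\Pi(0)=JP_y+(q\varsigma+u)P.
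\end{equation}
Commuting $B$ through $\bA$ gives $\mathcal M\Pi=-B\Pi+\bA^{-1}\binom10(\chi'P_2-\chi D\Pi_2(0))$. Its first component at $\lambda=0$ is $\mathcal MP_1=q\partial_yP_2-q^2P_1+q'P_2$. This is the first row of the second equation in \eqref{eq:ode}. The other row follows from the symmetry $(t,y)\mapsto(1-t,-L-y)$.

Both operators in \eqref{eq:CD} annihilate the Gaussian term of $K$, so consider the remaining part $\tilde K$. The first identity follows from \eqref{eq:Piy} and one integration by parts. The operator $B\bA$ is symmetric up to the boundary terms of $D^2$. Therefore
\[
(\mathcal M_p-\mathcal M_{p'^*})\tilde K=(\partial_{y'}-\partial_y)P_2Q_2+q(P_1Q_2-P_2Q_1).
\]
The operator on the left is $y-y'+2(x-x')\partial_y+(2x'-t\partial_y+t\partial_{y'})(\partial_y+\partial_{y'})$, which gives the second identity. Finally, the two differential operators in \eqref{eq:ode} commute, and $\cB$ is the Lagrange bilinear form of the second one. Its derivatives along the diagonal vanish by \eqref{eq:ode}.
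\end{proof}

\subsection{Evolution in time}

Define
\[
\square=\partial_t\partial_Y+\tfrac14\partial_X^2,\qquad \cK=\square+\tfrac1{12}N^{-2}\partial_Y^4 .
\]
The operator $\cK$ is the linearized KP operator. The KP and Toda equations are known to govern the distribution functions of the KPZ fixed point and of polynuclear growth \cite{QR22,MQR22}. The next statement is a local relative of those results. The important point is that it allows a weight depending on the past of $\cH$.

\begin{prop}\label{prop:dynamics}
As distributions in $(t,X,Y)$, we have $\cK\E_Ln^+=\cK\E_Ln^-=\mathfrak c$, where $\mathfrak c$ is a nonnegative measure. Let $0<t_0<T<1$, and let $\phi$ be real, smooth, and compactly supported on $[t_0,T]\times\R^2$. Let $f(X)$ and $g(X,t)$, $t_0\le t\le T$, be continuous with compact support in the lens. Put
\[
W_t=\exp\Bigl\{\ri\,\Xi_{t_0}(f)+\ri\int_{t_0}^t\Xi_{t'}(g)\,\rd t'+\ri\,\xi^+_t(\phi_Y)\Bigr\}.
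\]
Then, for $t_0\le t_1\le T$,
\begin{equation}\label{eq:dynamics}
\biggl|\E_LW_{t_1}-\E_LW_{t_0}-\int_{t_0}^{t_1}\E_L\Bigl[W_t\Bigl(\ri\,\Xi_t(g)+\ri\,\xi_t^+(\cK\phi)+\frac1{4N}\iint n^+(\phi^2)_{YY}\Bigr)\Bigr]\rd t\biggr|\le2\int|\phi|\,\rd\mathfrak c .
\end{equation}
\end{prop}

\begin{proof}
We prove the mirror statement for the lower family, in which the weight depends on the future. The proposition follows by the reflection $(t,y,\phi)\mapsto(1-t,-L-y,-\phi)$.

\emph{Step 1: an exact identity.} Consider the multi-layer polynuclear growth droplet $h_0>h_{-1}>\cdots$ of \cite{PS02}. Up-steps move left and down-steps move right, at unit speed. Pairs of steps are born on $h_0$ at the points of a Poisson process of intensity $2$. When two steps collide they disappear, and a pair is born on the next lower line. At each time, the law of the configuration is proportional to Lebesgue measure on the step positions of nonintersecting lines \cite{PS02}.

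Let $E=\{h_0(0,\epsilon^{-3})\le k_*\}$ with $k_*=\lfloor2\epsilon^{-3}-L\epsilon^{-1}\rfloor$. Let $k_*-\mathsf b(x,t)$ be the length of the longest Poisson chain from $(x,t)$ to $(0,\epsilon^{-3})$. For each $t$ we have $E=\{h_0(\cdot,t)\le\mathsf b(\cdot,t)\}$ almost surely. Put $m_k=\#\{j:h_j\ge k\}$, and say that a step between heights $k-1$ and $k$ has level $k$. For finitely many smooth $\varphi_k(x,t)$ supported inside both light cones, set
\[
I_t=\sum_k\Bigl(\sum_{\text{steps $x$ of level }k}\varphi_k(x,t)-\int m_k\,\partial_t\varphi_k\,\rd x\Bigr).
\]
Between births and collisions, $\dot I_t=\sum_k\int m_k(\partial_x^2-\partial_t^2)\varphi_k\,\rd x$. A birth at level $k$ adds $2\varphi_k$ to $I_t$, and a collision subtracts $2\varphi_k$.

We treat a collision and the birth it causes as two successive events. We index each event by the configuration that lacks the pair of steps involved. A collision occurs within time $\rd t$ when there is a dip of width less than $2\,\rd t$. By the description of the law, both kinds of events then have intensity $2\,\rd x\,\rd t$ times the law at time $t$. A birth at level $k$ requires height $k-1$ to be occupied and height $k$ to be empty, and a collision requires the opposite. The difference of these two indicators is $\Delta m_k=m_{k-1}-2m_k+m_{k+1}$. On $E$ there is one more restriction, namely that no birth occurs on $h_0$ where $h_0=\mathsf b$.

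Let $F_t$ have modulus one, be absolutely continuous in $t$, and depend only on the Poisson points after time $t$. For $W=Fe^{\ri I}$ we obtain
\begin{multline}\label{eq:png}
\frac{\rd}{\rd t}\E[W;E]=\E\Bigl[W\Bigl(\frac{\dot F}F+\sum_k\int\Bigl\{\ri\,m_k(\partial_x^2-\partial_t^2)\varphi_k\\
+2(e^{2\ri\varphi_k}-1)\bigl(\Delta m_k-\mathbf 1_{h_0=\mathsf b=k-1}\bigr)\Bigr\}\rd x\Bigr);E\Bigr].
\end{multline}

\emph{Step 2: the limit $\epsilon\to0$ with $L$ fixed.} Take $\varphi_k(x,t)=\frac14\epsilon^2\phi(\epsilon^3t,\epsilon^2x,\epsilon(k-2t))$. Taylor expansion gives
\[
\ri(\partial_x^2-\partial_t^2)\varphi+2\Delta(e^{2\ri\varphi}-1)=\epsilon^6\Bigl(\ri\bigl(\phi_{ty}+\tfrac14\phi_{xx}+\tfrac1{12}\phi_{yyyy}\bigr)-\tfrac14(\phi^2)_{yy}+o(1)\Bigr).
\]
Let $\mathfrak c_\epsilon$ be the nonnegative measure with $\int\phi\,\rd\mathfrak c_\epsilon=4\sum_k\iint\varphi_k\,\prob(h_0=\mathsf b=k-1\mid E)\,\rd x\rd t$. After conditioning on $E$ and integrating in time, the indicator in \eqref{eq:png} contributes at most $\int|\phi|\,\rd\mathfrak c_\epsilon$.

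The rescaled fields $h_0$ and $\mathsf b$ converge jointly, and locally uniformly, to the corresponding fields of the landscape \cite{DV21}. Their moments are bounded \cite{BDJ99}. At a fixed time, the correlation kernel of the lines converges to the extended Airy kernel \cite{PS02}. Hence integrals of $m_k$ converge to those of $n^-$, with moments and jointly with $h_0$.

By the Karlin--McGregor formula, the correlation functions of the steps are those of the particles, with one kernel argument shifted by $\pm1$ for each step. This shift does not affect the scaling limit. The first two moments then show that $\sum_{\text{steps}}\varphi-2\sum_j\int\varphi_{h_j}\rd x\to0$ in $L^2$. So each of the two terms in $I_t$ converges to $\frac12\iint n^-\phi_y$.

The part of \eqref{eq:png} that is linear in $\phi$, with $F=1$, now shows that $\mathfrak c_\epsilon$ converges to $(\partial_t\partial_y+\frac14\partial_x^2+\frac1{12}\partial_y^4)\E_Ln^-$. The contact event $\{h_0=\mathsf b\}$ is invariant under time reversal, so $n^+$ gives the same limit. The same linear identity gives the derivative of $\E[I_t\mid E]$, so centering $I_t$ costs a second $\int|\phi|\,\rd\mathfrak c_\epsilon$. Integrate \eqref{eq:png} in time and let $\epsilon\to0$. Replacing $\phi(t,x,y)$ by $L^{-1/2}\phi(t,X,Y)$ gives the claim.
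\end{proof}

We record a formula for the mean current. In unscaled variables,
\begin{equation}\label{eq:current}
\partial_y\E_Ln=K(p,p),\qquad \partial_x\E_Ln=(\partial_y-\partial_{y'})K(p,p')\big|_{p'=p}.
\end{equation}
The first identity is clear. For the second, we use $(\partial_x+\partial_{x'})\tilde K=(\partial_y^2-\partial_{y'}^2)\tilde K$, $\partial_t\tilde K=-\frac13(\partial_y^3+\partial_{y'}^3)\tilde K$, and $\cK\E_Ln=0$. They show that the two sides have the same derivatives in $y$ and in $x$. Both sides are odd in $x$, so they agree.

\section{Asymptotic analysis and proof of Theorem~\ref{thm:shape}}\label{sec:asymptotics}

From now on $p=(X,Y)$, and $K,P,Q$ denote $LK,L^{1/4}P,L^{1/4}Q$. Lemma~\ref{lm:ode} remains true after the substitution
\[
(x,y,\partial_x,\partial_y,L,q,q')\mapsto(X,Y,N^{-1}\partial_X,N^{-1}\partial_Y,1,q/\sqrt L,q'/L).
\]
By \eqref{eq:HM}, the last two entries are $2^{-1/2}+O(N^{-1})$ and $O(N^{-1})$.

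\subsection{The characteristic equation}

Put $\bP=(P,N^{-1}P_Y)$ and $\bQ=(Q,N^{-1}Q_Y)$. Then \eqref{eq:ode} takes the form
\begin{equation}\label{eq:system}
\partial_Y\bP=(N\mathsf M+O(1))\bP,\qquad\partial_X\bP=(N\mathsf M^2+O(1))\bP,
\end{equation}
where the error matrices have bounded derivatives. The matrix $\mathsf M$ has eigenvalues $w$ and eigenvectors $\mathbf p(z)=(1,-z,w,-wz)$, where $z$ runs over the four roots of
\begin{equation}\label{eq:curve}
Y+2Xw-tw^2+\tfrac12z^2=0,\qquad w=(z-z^{-1})/\sqrt2 .
\end{equation}
For $\bQ$ the rates are $-w$ in $Y$ and $-w^2$ in $X$, with eigenvectors $\mathbf q(z)=(1,z,-w,-wz)$. Let $z$ be a root at $p$ and $z'$ a root at $p'$. Substitution gives, up to $O(N^{-1})$,
\begin{equation}\label{eq:pairing}
\cB(\mathbf p(z),\mathbf q(z'))=-\sqrt2\,zz'\,\frac{Y-Y'+2(X-X')w}{z-z'} .
\end{equation}
At $p=p'$ this is $0$ for different roots and $-\sqrt2z^2/z_Y$ for equal roots. The form $P^\top JQ$ takes the value $1+zz'$ on this pair.

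The product of the four roots is $-t/(1-t)$. So there is always a positive root and a negative root, and at most one root lies in $\HH$. The \emph{liquid region} $\cD_t$ is the set of $p$ for which such a root exists. We denote that root by $z=z_t(p)$ and write $w=a+\ri b$, where $b>0$. In $\cD_t$ the four roots are distinct and the eigenvectors form a basis. Given $z=Re^{\ri\theta}\in\HH$, equation \eqref{eq:curve} determines $(X,Y)$, with
\begin{equation}\label{eq:X}
X=-\cos\theta\;\frac{(1-t)R^2+tR^{-2}}{\sqrt2\,(R+R^{-1})}.
\end{equation}
Thus $z_t:\cD_t\to\HH$ is a diffeomorphism, and its inverse is smooth up to $\R\setminus\{0\}$. Set
\[
S=\frac{z^3+3z}{6\sqrt2}+Yw+Xw^2-\frac t3w^3,\qquad \bar n=\frac{\Im S}\pi,\qquad\bar\rho=\frac b\pi,
\]
and let $\bar n=\bar\rho=0$ outside $\cD_t$. Equation \eqref{eq:curve} gives $\partial_zS=0$, so $S_Y=w$ and $S_X=w^2$. Eliminating $X$ and $Y$ yields
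\begin{equation}\label{eq:nbar}
\bar n=\frac{2b^3}{3\pi}\bigl(\mathsf t(|z|)-t\bigr),\qquad \mathsf t(R)=\frac{R^3+3R}{(R+R^{-1})^3}.
\end{equation}
The function $\mathsf t$ is the inverse of $R(\cdot)$ in \eqref{eq:s}. So inside $\cD_t$, $\bar n$ vanishes exactly where $|z|=R(t)$. There \eqref{eq:curve} and \eqref{eq:X} give
\[
X=-\ell(t)\cos\theta,\qquad Y=\cF(X,t),\qquad b=\sin\theta/\sqrt{2s(1-s)}.
\]
In particular, $z(X,t)=z_t(X,\cF)$ and $\Xi=N\bar\rho(X,\cF)\,(U_0-\E_LU_0)$.

The boundary of $\cD_t$ corresponds to real double roots $z=\mp R(\sigma)$. For such a fixed $z$, the quantities $X-tw$ and $Y+tw^2$ do not depend on $t$, and $w=\pm\ell'(\sigma)$. Hence the complement of $\cD_t$, which we call the \emph{frozen region}, is
\[
\{|X|\ge\ell(t),\ \cF\le Y\le\cF^+\}.
\]
Here $\cF^+$ is given by the second line of \eqref{eq:shape}, with the tangency time $\sigma^+>t$ in place of $\sigma$. For $|X|>\ell(t)$,
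\begin{equation}\label{eq:curv}
\cF_{XX}=-\frac2{t-\sigma},\qquad\cF^+_{XX}=\frac2{\sigma^+-t}.
\end{equation}
Near the cusps $|X|=\ell(t)$, both $t-\sigma$ and $\sigma^+-t$ have order $(|X|-\ell)^{1/2}$.

\subsection{Asymptotics of the kernel}

Expand $\bP$ and $\bQ$ in their eigenbases. Let $\alpha/z$ and $-\beta/(\sqrt2z)$ be the coefficients of $\mathbf p(z)$ and $\mathbf q(z)$ for the root $z\in\HH$.

\begin{lm}\label{lm:wkb}
The following hold locally uniformly in $\cD_t$. The coefficients of the real roots in $\bP$ and $\bQ$ are $O(|\alpha|/N)$ and $O(|\beta|/N)$. The gradients of $\log\alpha-NS$ and $\log\beta+NS$ are bounded. For a real number $\nu=\nu(L,t)\ne0$,
\[
\alpha\beta=\frac{\nu}{2\pi\ri}\,z_Y\,(1+O(N^{-1})).
\]
\end{lm}

\begin{proof}
It is enough to argue along a subsequence of any sequence with $L\to\infty$ and $t$ convergent in $(0,1)$.

\emph{Step 1: local solutions.} Fix $p_0\in\cD_t$ and let $e=(-1,2a(p_0))$. Write \eqref{eq:system} in the eigenbasis and divide by $e^{NS}$. In direction $e$, the rate of a real root $z_k$ at $p_0$ has real part
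\begin{equation}\label{eq:gap}
-N\bigl((w_k-a)^2+b^2\bigr)<0 .
\end{equation}
For small $\delta$, it stays negative near $p_0$ in both directions $e\pm(0,\delta)$. In these directions the rate of $\bar z$ is purely imaginary and has order $N$.

Take a small parallelogram $O$ around $p_0$ with these side directions, and start from $\mathbf p(z)$ at its initial corner. Gronwall's inequality bounds all four coefficients on $O$. Duhamel's formula shows that those of the real roots are $O(N^{-1})$. One integration by parts gives the same for $\bar z$. We obtain an exact solution
\[
\hat\bP=\gamma e^{NS}(\mathbf p(z)+O(N^{-1}))\quad\text{on }O,\qquad|\gamma|\asymp1,\quad|\nabla\gamma|\le C .
\]
By reflection there is a similar solution $\hat\bQ$ with the factor $e^{-NS}$.

By \eqref{eq:pairing} and the constancy of $\cB$, we can write $\bP=2\Re(c\hat\bP)+\bP^\perp$, with a constant $c$ and $\cB(\bP^\perp,\hat\bQ)=0$. The solution $\bP^\perp$ stays within angle $O(N^{-1})$ of the span of the two real eigenvectors. Hence
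\begin{equation}\label{eq:split}
|\bP|\asymp|c|e^{N\Re S}+|\bP^\perp| .
\end{equation}
By \eqref{eq:gap}, $|\bP^\perp|e^{-N\Re S}$ grows exponentially in direction $-e$, at a rate of order $N$. The same holds for $\bQ$, with a constant $c'$ and the opposite direction.

\emph{Step 2: $|\bP||\bQ|\le e^{o(N)}$.} The functions $N^{-1}\log|\bP|$ and $N^{-1}\log|\bQ|$ are uniformly Lipschitz. So it suffices to consider a fixed $p_0$ with $Y\ne-\frac12$ and $z\ne\ri$. At such a point the four $w_k$ are distinct, and $1+z_jz_k\ne0$ for all $j,k$.

Suppose that $|\bP(p_0)||\bQ(p_0)|\ge e^{\delta N}$. Normalize both vectors at $p_0$ and magnify the coordinates by $N$. Along a subsequence they converge smoothly to nonzero solutions of the systems with frozen coefficients. By \eqref{eq:CD}, $-NP^\top JQ$ is the $Y$-derivative of the density $K(p,p)\ge0$, whose local integrals are $O(N)$ by \eqref{eq:crude}. So the limits, with coefficients $c_j$ and $c'_k$, satisfy
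\[
\sum_{j,k}c_jc'_k(1+z_jz_k)\,e^{(w_j-w_k)Y+(w_j^2-w_k^2)X}\equiv0 .
\]
The exponents with $j\ne k$ are distinct and nonzero, so $c_jc'_k=0$ for $j\neq k$. This leaves exactly one nonzero term, a contradiction.

\emph{Step 3: continuation.} Call a point \emph{good} if $\log|\bP|-N\Re S$ and $\log|\bQ|+N\Re S$ are $o(N)$ near it. Near a good point, the growth found in Step~1 forces $\bP^\perp$ and $\bQ^\perp$ to be exponentially small relative to $\bP$ and $\bQ$. So if $O$ contains a good point, then $|c|$ and $|c'|$ are $e^{o(N)}$. Now \eqref{eq:split} gives the required lower bounds throughout $O$, and Step~2 gives the upper bounds. Thus all of $O$ is good. Since $\cD_t$ is connected, it remains to find one good point.

On $X=0$ we have $Q=P$ and $\Re S=0$, so $|\bP|\le e^{o(N)}$ there by Step~2. By \eqref{eq:crude}, the density exceeds $1$ at some point $p_L$ of a fixed segment of $\{X=0,\ Y>0\}$. By \eqref{eq:CD}, $|\bP(p_L)|\ge N^{-C}$. We may assume that $p_L\to p_0$. The two real eigenvalues at $p_0$ are nonzero and have opposite signs. Hence $\bP^\perp$ grows exponentially from $p_L$ in at least one vertical direction, and so $\bP^\perp(p_L)$ is exponentially small. Therefore $|c|=e^{o(N)}$, and likewise $|c'|=e^{o(N)}$. As above, $p_0$ is good.

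The first two claims follow. On each $O$, \eqref{eq:pairing} shows that $\alpha\beta/z_Y$ equals the constant $cc'\cB(\hat\bP,\hat\bQ)$, up to a factor $1+O(N^{-1})$. By \eqref{eq:CD}, $\cB(P,Q)=0$ at $p=p'$. So this constant is purely imaginary to the same accuracy.
\end{proof}

Let $\omega(p,p')=|\alpha(p)/\alpha(p')|$. This factor cancels from all correlation functions. Below, a superscript $+$ denotes a quantity itself and $-$ its complex conjugate.

\begin{prop}\label{prop:kernel}
We have $\nu\to1$. On compact vertical segments in $\cD_t$,
\begin{equation}\label{eq:sine}
\frac{K(p,p')}{\omega(p,p')}=\nu\,\frac{\sin\pi N(\bar n(p)-\bar n(p'))}{\pi(Y-Y')}+O(1).
\end{equation}
For $p,p'$ in a compact subset of $\cD_t$ with $|X-X'|\ge N^{-1/4}$,
\begin{equation}\label{eq:offdiag}
K(p,p')=\sum_{\iota,\iota'=\pm}\frac{\alpha^\iota(p)\beta^{\iota'}(p')}{z^\iota(p)-z^{\iota'}(p')}+O(N^{-1/4})\,\omega(p,p').
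\end{equation}
\end{prop}

\begin{proof}
For $X=X'$, insert Lemma~\ref{lm:wkb} and \eqref{eq:pairing} into $K=\cB/(Y-Y')$. For $|Y-Y'|\ge1/N$ this gives \eqref{eq:sine} with error $O(|\nu|)$. For $|Y-Y'|\le1/N$, the error in the numerator vanishes at $Y=Y'$ and has derivative $O(|\nu|)$ by \eqref{eq:system}. So the same bound holds. In particular, the density is $\nu(N\bar\rho+O(1))$. Since $b(0,Y)\sim\sqrt{Y/(1-t)}$ as $Y\to\infty$, comparison with \eqref{eq:crude} gives $\nu\to1$.

Now let $\Delta=X-X'$ and $v=-(Y-Y')/(2\Delta)$. By \eqref{eq:CD},
\begin{equation}\label{eq:Kode}
N^{-1}\partial_YK=vK+\cB/(2\Delta),\qquad N^{-1}(\partial_Y+\partial_{Y'})K=-P^\top JQ .
\end{equation}
We first prove a rough bound. Consider a square of side $1/N$ in the variables $(Y,Y')$. On it, $P^\top JQ/\omega$ is close to a nonzero exponential polynomial, because $1+zz'$ and $1+z\bar z'$ cannot both vanish. By the second equation in \eqref{eq:Kode}, the average of $|K(p',p)|/\omega(p',p)$ over the square is bounded below.

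On the other hand, $K(p,p')K(p',p)$ is a product of two densities minus a two-point function. So its absolute integral over the square is $O(N^2)$ by \eqref{eq:crude}. Hence $|K(p,p')|\le CN^4\omega$ somewhere in the square. Gronwall's inequality and \eqref{eq:Kode} then give
\begin{equation}\label{eq:rough}
|K(p,p')|\le CN^4e^{C/|\Delta|}\omega(p,p').
\end{equation}

Let $\mathcal E$ be the difference between $K$ and the sum in \eqref{eq:offdiag}. Using \eqref{eq:Kode}, the heat equation $N\partial_XK=\partial_Y^2K$, Lemma~\ref{lm:wkb}, and \eqref{eq:pairing}, we find
\[
N^{-1}\partial_Y\mathcal E=v\mathcal E+O\Bigl(\frac{\omega}{N|\Delta|^2}\Bigr),\qquad
N^{-1}\partial_X\mathcal E=\Bigl(v^2-\frac1{2N\Delta}\Bigr)\mathcal E+O\Bigl(\frac{\omega}{N|\Delta|^3}\Bigr).
\]
Since $v$ is real, the computation \eqref{eq:gap} applies to it. Along the vector field $(-1,2a(p))$, the function $\mathcal E/\omega$ solves a scalar equation with damping at least $Nb^2/2$ and forcing $O(|\Delta|^{-3})$. Integrate over an arc of length $c|\Delta|$ ending at $p$, and use \eqref{eq:rough} at its starting point. This gives $\mathcal E/\omega=O(N^{-1}|\Delta|^{-3})$, which proves \eqref{eq:offdiag}.
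\end{proof}

\subsection{Proof of Theorem~\ref{thm:shape}}

By Lemma~\ref{lm:wkb} and \eqref{eq:system}, the kernel $N^{-1}K(X,Y+\frac yN;X,Y+\frac{y'}N)$ converges with all derivatives to
\[
e^{a(y-y')}\frac{\sin b(y-y')}{\pi(y-y')}.
\]
So \eqref{eq:current} gives $N^{-1}\nabla\E_Ln\to(2ab,b)/\pi=\nabla\bar n$ in $\cD_t$. Along subsequences, $N^{-1}\E_Ln-\bar n$ therefore converges to a constant in $\cD_t$. By monotonicity in $Y$, it converges to the same constant in the frozen region. At $(X,0)$ with $X$ large, both $\bar n$ and $\lim N^{-1}\E_Ln$ vanish, so the constant is zero.

By \eqref{eq:poincare} and \eqref{eq:crude}, smooth vertical averages of $\xi$ have bounded moments. Using monotonicity once more,
\begin{equation}\label{eq:lln}
|N^{-1}n(p)-\bar n(p)|\le\epsilon\quad\text{is overwhelmingly likely, for every }\epsilon>0 .
\end{equation}
If $|X|\le\ell(t)$, then $\bar n(X,\cdot)$ is strictly increasing and vanishes at $\cF$. So $|U_0-\cF|\le\epsilon$ is overwhelmingly likely. For $|X|>\ell(t)$, \eqref{eq:lln} gives only the lower bound on $U_0$.

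For the upper bound, fix $X_*>\ell(t)$ and let $\mathsf l$ be the tangent line to $\cF$ at $X_*$. By \eqref{eq:curv}, $\cF\le\mathsf l$ on $[\ell,\infty)$. Choose $X_2>X_*$ with $-X_2^2/t<\mathsf l(X_2)$, and let $j=\lfloor\epsilon^2N\rfloor$. It is overwhelmingly likely that $U_0\le\mathsf l+\epsilon$ at $\ell$ and at $X_2$. It is also overwhelmingly likely that $U_{-j}\le\mathsf l+\epsilon$ on all of $[\ell,X_2]$. Indeed, \eqref{eq:lln} and Lemma~\ref{lm:poincare} give $\E_LU_{-j}\le\cF+o(1)$, and (P1) with Kolmogorov's criterion controls the centered curve.

On this event, (P2) dominates the $j$ curves $U_0,\dots,U_{1-j}$ by $j$ nonintersecting Brownian excursions above $\mathsf l+\epsilon$. Their height is $O(\sqrt{j/N})=O(\epsilon)$, except with probability $e^{-cj}$. This proves the first claim of the theorem. The second follows from the first and Lemma~\ref{lm:poincare}.\qed

\medskip
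Theorem~\ref{thm:shape} and \eqref{eq:crude} show that $\|n^-\|_k$ decays faster than any power of $N$ on compact subsets of $\{Y>\cF\}$. Since $\mathfrak c=\cK\E_Ln^-$ is nonnegative, testing it against a smooth cutoff gives
\begin{equation}\label{eq:nocontact}
\int|\phi|\,\rd\mathfrak c\to0\qquad\text{for bounded $\phi$ with compact support in }\{Y>\cF\}.
\end{equation}

\section{Fluctuations at a fixed time}\label{sec:fixed}

Let $\mathsf H$ be the Hilbert space obtained by completing the signed measures on $\HH$ under $\langle\mu,\mu'\rangle=\iint\sG\,\rd\mu\,\rd\mu'$. We view a measure on $\R^2$ as an element of $\mathsf H$ by restricting it to $\cD_t$ and pushing it forward by $z_t$. We write $|\cdot|_t$ for the resulting norm. A function $\psi(X,Y)$ stands for $\psi\,\rd X\rd Y$. A function $f(X)$ on $(-\ell,\ell)$ stands for the measure $f\,\rd X$ on the graph of $\cF(\cdot,t)$.

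On bounded subsets of $\cD_t$ we have $|X-X'|\le C|z-z'|$, so $\sG\le C(1+|\log|X-X'||)$. Hence, if $\mu$ is supported in a fixed bounded set and the restriction of $|\mu|$ to $\cD_t$ has $X$-marginal $m$, then
\begin{equation}\label{eq:Lp}
|\mu|_t\le C\|m\|_{L^{9/8}(\R)} .
\end{equation}

\subsection{The counting function}

\begin{prop}\label{prop:clt}
For $\psi\in C_c(\R^2)$, $\xi_t(\psi)$ converges with all moments to a centered Gaussian of variance $|\psi|_t^2$.
\end{prop}

\begin{proof}
Fix distinct $X_1,\dots,X_k$. Let $f_j$ be smooth, with compact support in the liquid part of the line $X=X_j$. The joint cumulant of the variables $-\int\xi(X_j,Y)f_j'(Y)\,\rd Y$ is
\[
(-1)^{k-1}\sum_{\pi\text{ a $k$-cycle}}\int\prod_{j=1}^kf_j(Y_j)K(p_j,p_{\pi(j)})\,\rd Y_j .
\]
Insert \eqref{eq:offdiag}. Each point $p_j$ carries a factor $\alpha^\iota\beta^{\iota'}$. If $\iota\ne\iota'$, this factor is $e^{\pm2\pi\ri N\bar n}$ times a Lipschitz amplitude, and the term tends to zero. If $\iota=\iota'$, it tends to $\iota z_Y^\iota/(2\pi\ri)$. We now argue as in \cite{Ken08}. The sum $\sum_\pi\prod_j(z_j-z_{\pi(j)})^{-1}$ vanishes identically for $k\ge3$. For $k=2$, the remaining terms add up to $\partial_{Y_1}\partial_{Y_2}\sG$. So the limit is Gaussian with covariance $\iint\sG f_1'f_2'$.

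Next we replace $f_j'$ by a general $\psi_j\in C_c(\R)$. Equation \eqref{eq:curve} gives $\bar\rho+|\bar n|^{1/3}\le C(1+|Y|)^{1/2}$. So \eqref{eq:poincare} and \eqref{eq:lln} imply
\[
\limsup_{L\to\infty}\Bigl\|\int\xi(X,Y)\psi(Y)\,\rd Y\Bigr\|_k^2\le C_k\int_{(X,Y)\in\cD_t}(1+|Y|)\psi^2\,\rd Y .
\]
Derivatives $f'$ as above are dense for this norm. Indeed, each liquid component of a vertical line is unbounded. So the integral of $\psi$ over it can be cancelled by a multiple of $(|Y|\log M)^{-1}\mathbf 1_{M\le|Y|\le M^2}$, whose squared norm is $O(1/\log M)$. This correction does not affect the limiting covariance, because $\sG(z,z')\to0$ as $z\to0$ or $z\to\infty$.

Finally, integrate the joint moments over $X_1,\dots,X_k$. They are uniformly bounded by \eqref{eq:poincare}, so dominated convergence applies.
\end{proof}

\subsection{From the counting function to the height}

\begin{prop}\label{prop:trace}
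Let $f\in C_c((-\ell,\ell))$ and $\psi\in C_c(\R^2)$. Then $\xi_t(\psi)+\Xi_t(f)$ converges with all moments to a centered Gaussian of variance $|\psi-f|_t^2$. Moreover, $\|\Xi_t(f)\|_k\le C_k\|f\|_\infty$ when the support of $f$ stays in a compact part of the lens.
\end{prop}

The proof needs a rigidity estimate and a comparison between neighboring curves. Throughout, $X$ ranges over a compact subset of $(-\ell,\ell)$. Let $Y_L(X)$ be the zero of $\E_Ln(X,\cdot)$, so that $Y_L\to\cF$ uniformly. Put $\rho_L=\bar\rho(X,Y_L)$ and $\gamma_j=Y_L+j/(N\rho_L)$.

\begin{lm}\label{lm:rigid}
For $|j|\le N^{1/2}$ we have $\|N(U_j-\gamma_j)\|_k\le C_k\sqrt{\log N}$.
\end{lm}

\begin{proof}
Let $h$ have bounded variation, with support in a compact liquid segment. Use \eqref{eq:sine} with $N\bar n$ as the variable of integration. Since the variance for the sine process is $O(\log N)$, we get
\[
\Var\sum_jh(U_j(X))=\nu(1-\nu)N\int h^2\bar\rho\,\rd Y+O(\log N).
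\]
For a fixed smooth $h$ the left side is bounded, by \eqref{eq:poincare}. Hence $\nu=1+O(N^{-1}\log N)$, and the variance is $O(\log N)$ for every such $h$.

The variable $n(p)$ is a statistic of this kind plus a smooth vertical average of $n$. So $\Var n(p)\le C\log N$. Also $\partial_Y\E_Ln=N\bar\rho+O(\log N)$. By Chebyshev's inequality, $N|U_j-\gamma_j|\le C\sqrt{\log N}$ with probability at least $3/4$. Now apply (P1).
\end{proof}

\begin{lm}\label{lm:gaps}
Let $|j|<N^{1/2}-1$ and $|h|\le1$. The standard deviation of $V=\int h(X)\,N(U_{j+1}-U_j)\,\rd X$ is $O(N^{-1/20})$.
\end{lm}

\begin{proof}
We work in the bridge model, with $M$ large and the endpoints slightly separated. Let $g(x)=N(U_{j+1}-U_j)(x/N)$, on an interval of length $O(N)$. Under the Gaussian reference measure, $g$ is a Brownian bridge of variance $4$.

Divide the interval into cells of length $N^{1/10}$. For cell $i$, let $N^{1/20}\zeta_i$ be the value of $g$ at the midpoint minus the average of its two end values. Subtract the corresponding tent functions from $g$. Condition on the remainder, on $U_j+U_{j+1}$, and on all other curves. The $\zeta_i$ are then independent standard Gaussians restricted to intervals $[a_i,b_i]$. Decreasing $\zeta_i$ moves the two curves toward each other, and they touch when $\zeta_i=a_i$.

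By Lemma~\ref{lm:rigid}, with probability tending to one, $g\le N^{1/20}$ at all ends and midpoints of cells. Then $|a_i|\le1$ for all $i$. In that case, $\zeta_i\le a_i+N^{-1/10}$ has conditional probability at least $cN^{-1/10}$, and it forces $\min g\le N^{-1/20}$ on the cell. Group the cells into blocks of length $N^{3/10}$. It follows that the event
\[
\mathcal G=\{\min g\le N^{-1/20}\text{ on every block}\}
\]
has probability tending to one.

For two configurations in $\mathcal G$, the difference $g-\tilde g$ has modulus at most $N^{-1/20}$ somewhere in each block. By Cauchy--Schwarz,
\[
|V-\tilde V|\le CN^{-1/20}+CN^{-1/5}\|(g-\tilde g)'\|_{L^2}.
\]
A Gaussian measure conditioned on a convex set satisfies $\mu(A)\mu(B)\le e^{-d(A,B)^2/4}$, where $d$ is the Cameron--Martin distance. This follows from the Pr\'ekopa--Leindler inequality, as in \cite{Mau91}. Apply it to the parts of $\mathcal G$ where $V$ is below its lower quartile and above its upper quartile. We find that the interquartile range of $V$ is $O(N^{-1/20})$, and (P1) finishes the proof.
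\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
Let $\varrho$ be a smooth probability density with compact support, and $\varrho_\delta=\delta^{-1}\varrho(\cdot/\delta)$. Put
\[
A_\delta(X)=\int\xi(X,Y)\varrho_\delta(Y-Y_L)\,\rd Y,\qquad f_L=f\,\bar\rho(X,\cF)/\rho_L .
\]

First take $\delta=m/N$ with $m\asymp N^{1/100}$. Up to a constant, $A_\delta$ is the sum over $j$ of $\int_{U_j}^\infty\varrho_\delta(Y-Y_L)\,\rd Y-\mathbf 1_{j\le0}$. Expand each term around $\gamma_j$. Lemma~\ref{lm:rigid} gives, in $L^2$,
\[
A_{m/N}=-\sum_j\varrho_{m/N}(\gamma_j-Y_L)(U_j-\E_LU_j)+O(m^{-1}\log N).
\]
The weights add up to $N\rho_L(1+O(m^{-1}))$. Replacing each $U_j$ by $U_0$ and integrating against $f_L$ produces $O(m)$ terms of the form in Lemma~\ref{lm:gaps}. Therefore
\begin{equation}\label{eq:micro}
\Bigl\|\Xi_t(f)+\int f_LA_{m/N}\,\rd X\Bigr\|_2=o(1)\|f\|_\infty .
\end{equation}

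Next, for small $\delta\ge m/N$, the difference $A_\delta-A_{2\delta}$ is a centered linear statistic of a bounded function supported on a length $O(\delta)$. Its variance is $O(\log N)$, by the proof of Lemma~\ref{lm:rigid}. It is also $O(1/\delta)$, by \eqref{eq:poincare}. By \eqref{eq:offdiag}, its covariance at $X$ and $X'$ is $O(\delta^2|X-X'|^{-2})$ when $|X-X'|\ge N^{-1/4}$. Hence
\[
\Bigl\|\int f_L(A_\delta-A_{2\delta})\,\rd X\Bigr\|_2^2\le C\bigl(\delta^{1/2}+N^{-1/4}\log N\bigr)\|f\|_\infty^2 .
\]
Summing over dyadic scales and using \eqref{eq:micro}, we get for each small fixed $\delta$
\[
\Bigl\|\Xi_t(f)+\int f_LA_\delta\,\rd X\Bigr\|_2\le(C\delta^{1/4}+o(1))\|f\|_\infty .
\]
With \eqref{eq:poincare} and (P1), this proves the moment bound. For fixed $\delta$, \eqref{eq:poincare} lets us replace $f_L,Y_L$ by $f,\cF$. Since $f\varrho_\delta(Y-\cF)\to f$ in $\mathsf H$ as $\delta\to0$, Proposition~\ref{prop:clt} gives the convergence.
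\end{proof}

\section{The wave equation above the limit shape}\label{sec:wave}

This section is deterministic. It supplies the test functions to be used in Proposition~\ref{prop:dynamics}.

\begin{prop}\label{prop:control}
Let $t_0\in(0,1)$ and $g\in C_c^\infty(\Omega\cap\{t>t_0\})$. There is $T<1$, later than the support of $g$, such that for each $\epsilon>0$ there is $C_\epsilon$ with the following property. For every $\eta>0$ there are smooth functions $\phi(t,X,Y)$ and $\tilde g(X,t)$, $t_0\le t\le T$, with compact supports in $\{Y>\cF\}$ and in $\Omega$, such that
\begin{equation}\label{eq:control}
|\phi_Y|_T+\int_{t_0}^T|\tilde g-g|_t\,\rd t\le\epsilon,\qquad
\int_{t_0}^T|\square\phi-\tilde g|_t\,\rd t\le\eta,\qquad
\int_{t_0}^T\!\!\iint\bar\rho\,|\phi\phi_Y|\le C_\epsilon .
\end{equation}
\end{prop}

It matters that $C_\epsilon$ does not depend on $\eta$. To achieve this we solve a boundary value problem exactly, and control its solution at the cusps.

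\subsection{Reflected solutions}

Let $\cF^0$ be the quadratic function in the first line of \eqref{eq:shape}, extended to all $X$. We have $-2/t<\cF^0_{XX}<2/(1-t)$. So \eqref{eq:curv} gives $\cF<\cF^0<\cF^+$ for $|X|>\ell$. Introduce
\[
\tau=\tfrac{\sqrt3}2\log R(t),\qquad\sx=\frac X\ell,\qquad Z=\frac{\sqrt3\,(Y-\cF^0)}{4s(1-s)},\qquad\varphi=\ell^{1/2}\phi .
\]
Using $\cF^0_X=-2X\ell'/\ell$ and $\frac14(\cF^0_X)^2-\cF^0_t=s'(1-\sx^2)$, one finds
\begin{equation}\label{eq:flat}
4\ell^{5/2}\,\square\phi=\partial_Z\bigl(\varphi_\tau+(\kappa+cZ)\varphi_Z\bigr)+\varphi_{\sx\sx},\qquad\kappa=1-\sx^2,\quad c=\tfrac4{\sqrt3}(2s-1).
\end{equation}
The graph of $\cF$ over the lens becomes the \emph{floor} $\{Z=0,\ |\sx|<1\}$.

Near a cusp put $d=|\sx|-1$. Let $\zeta$ be the largest real root of $\zeta^3/3-d\zeta=Z/\sqrt2$, and set
\[
r=(\zeta^2-d)^{1/2}\asymp|d|^{1/2}+Z^{1/3}.
\]
By \eqref{eq:curv}, near the cusps the liquid part of $\{Z>0\}$ lies in $\Sigma=\{Z\ge c_0\max(d,0)^{3/2}\}$, for a small $c_0>0$.

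Fix a compact interval $[\tau_-,\tau_+]$ and $M>2$. A \emph{source} is a smooth function on $\{Z\ge0\}$ with compact support in $\{\tau_-<\tau<\tau_+,\ |\sx|<2,\ 0\le Z<1\}$.

\begin{lm}\label{lm:reflect}
For every source $\mathsf f$ there is a solution $\phi$ of $\square\phi=\mathsf f$ on $\{\tau_-\le\tau\le\tau_+,\ |\sx|<M,\ Z>0\}$ with the following properties. It is smooth in this region and up to the floor. It vanishes on the floor and for $Z\ge Z_*$, where $Z_*$ depends only on $\tau_\pm$. In $\Sigma$, near the cusps,
\begin{equation}\label{eq:symbol}
|\partial_\tau^i\partial_d^j\partial_Z^k\varphi|\le C_{ijk}\,r^{-\gamma-2j-3k}\qquad\text{with }\gamma=3/4.
\end{equation}
Each of these bounds, and each local bound elsewhere, is controlled by finitely many derivatives of $\mathsf f$.
\end{lm}

\begin{proof}
\emph{Step 1: existence.} Absorb the factor $4\ell^{5/2}$ into $\mathsf f$. Replace $\partial_\sx^2$ by the Dirichlet Laplacian $\Delta$ on a fine grid in $[-M,M]$ that avoids $\pm1$. Consider
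\begin{equation}\label{eq:transport}
\varphi_\tau+(\kappa+cZ)\varphi_Z=\int_Z^\infty(\Delta\varphi-\mathsf f)\,\rd Z',\qquad\varphi|_{Z=0}=0\text{ where }\kappa>0,
\end{equation}
with zero initial data. This is a finite system of transport equations with inflow boundary conditions. Iteration along characteristics gives a smooth solution supported in $Z\le Z_*$. We bound
\[
E_m=\|\mathsf f\|_{C^m}^2+\sum_{i+k\le m}\|Z^k\partial_Z^k\partial_\tau^i\varphi\|_{L^2}^2
\]
uniformly in the mesh. Integrals below include the sum over the grid.

The function $\psi=\partial_\tau^i\varphi$ solves \eqref{eq:transport}, with the differentiated source and extra terms $Z\partial_Z\partial_\tau^{i'}\varphi$, $i'<i$. Test this equation against $\psi$. The boundary terms are $\frac12\int\kappa\psi^2|_{Z=0}$ and $-\frac12\int|\nabla\int_0^\infty\psi\,\rd Z|^2$, and both are nonpositive. So $\frac{\rd}{\rd\tau}\|\psi\|^2\le CE_m$.

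For $1\le k\le m-i$, put
\[
I_k=\int\kappa Z^{2k-1}(\partial_Z^k\psi)^2,\qquad D_k=\int Z^{2k-1}|\nabla\partial_Z^{k-1}\psi|^2\ge0,\qquad I_0=0 .
\]
Apply $\partial_Z^k$ to the equation. Test the result against $Z^{2k}\partial_Z^k\psi$ and against $Z^{2k-1}\partial_Z^{k-1}\psi$. Integration by parts gives
\[
\tfrac12\tfrac{\rd}{\rd\tau}\|Z^k\partial_Z^k\psi\|^2\le kI_k-kD_k+CE_m,\qquad I_k+D_k\le(2k-1)(k-1)I_{k-1}+CE_m .
\]
For $k=1$ we again dropped the nonpositive term $\frac12\int\kappa\psi^2|_{Z=0}$. By induction $I_k\le CE_m$, and so $E_m'\le CE_m$.

A weak limit of the discrete solutions solves $\square\phi=\mathsf f$ and obeys the same bounds. For $|\sx|<1$ it satisfies \eqref{eq:transport} against test functions that need not vanish at $Z=0$. So its trace on the floor is zero.

\emph{Step 2: \eqref{eq:symbol} with $\gamma=5/2$.} Where $Z>0$, all derivatives in $\tau$ and $Z$ are locally in $L^2$, and the equation then controls the derivatives in $\sx$. Near the floor, \eqref{eq:flat} is an elliptic Dirichlet problem in $(\sx,Z)$ with right side $\mathsf f-\partial_Z\varphi_\tau$. Elliptic regularity, applied to all the $\partial_\tau^i\varphi$ together, gives smoothness up to the floor.

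Near a cusp, rescale the region $r\asymp\delta$ by $d\mapsto d/\delta^2$ and $Z\mapsto Z/\delta^3$. The equation keeps its form, with a factor $\delta$ in front of $\varphi_\tau+cZ\varphi_Z$. The norms from Step~1 become $O(\delta^{-5/2})$. The rescaled part of $\Sigma$ meets $Z=0$ only where $d<0$. So the same local estimates give \eqref{eq:symbol} with $\gamma=5/2$. Since $\varphi$ vanishes on the floor, we also get $|\varphi|\le C\zeta r^{-7/2}$.

\emph{Step 3: improving the exponent.} Let $\cT=\partial_d^2-2d\,\partial_Z^2$. Differentiating the cubic shows that $\cT\zeta=0$. The first two $Z$-derivatives of $\zeta$ are multiples of $B=r^{-2}$ and of $\zeta r^{-6}$, and $B_d^2-2dB_Z^2=B^4$. Therefore
\[
\cT(\zeta r^{-6})=0,\qquad\cT r^{-\mu}=-\tfrac14\mu(2-\mu)r^{-\mu-4}.
\]
Suppose that \eqref{eq:symbol} holds with $\gamma=\mu+1$, where $0<\mu<2$. Let $\tilde\varphi$ be $\varphi$ times a cutoff that equals $1$ near the cusp. By \eqref{eq:flat}, $|\cT\tilde\varphi|\le Cr^{-\mu-4}$. For fixed $\tau$, large $C'$, and any $\epsilon>0$, the function
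\[
V=\pm\tilde\varphi-C'r^{-\mu}-\epsilon\zeta r^{-6}
\]
satisfies $\cT V>0$ in $\Sigma$. It is negative on the floor, near the cusp, and far from the cusp.

We show that $V\le0$, by the argument of Agmon, Nirenberg, and Protter \cite{ANP53}. Otherwise $V$ has a positive maximum on $\Sigma$ at some point $p$. Since $\cT$ is degenerate elliptic for $d\le0$, we must have $d>0$ at $p$. Let $D_\pm=\sqrt{2d}\,\partial_Z\pm\partial_d$. Then
\[
D_+\bigl(d^{-1/4}D_-V\bigr)=-d^{-1/4}\cT V+\tfrac14d^{-5/4}D_+V .
\]
The flow line of $D_+$ from $p$ to infinity stays in $\Sigma$. Integrating along it, with $d$ as the parameter, gives
\[
\bigl(d^{-1/4}D_-V\bigr)(p)=\int d^{-1/4}\,\cT V+\frac5{16}\int d^{-9/4}\bigl(V(p)-V\bigr)>0 .
\]
But $D_-$ points into $\Sigma$, so this contradicts maximality.

Letting $\epsilon\to0$ gives $|\varphi|\le C'r^{-\mu}$. Interpolating this with the bounds on high derivatives from Step~2 gives \eqref{eq:symbol} for every $\gamma>\mu$. Two rounds of this argument, starting from $\gamma=5/2$, reach every $\gamma>1/2$.
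\end{proof}

\subsection{Proof of Proposition~\ref{prop:control}}

Let $\tau_-=\tau(t_0)-1$. Choose $T$ so that $\tau_+=\tau(T)$ exceeds all values of $\tau$ on the support of $g$ by at least $5$. Choose $M$ so that the liquid part of $\{0\le Z\le Z_*\}$ lies in $|\sx|<M-1$.

Let $\mathcal V$ be the space of all $\phi$ with the smoothness, vanishing, and cusp properties listed in Lemma~\ref{lm:reflect}. Let $\mathcal V_0$ consist of those $\phi\in\mathcal V$ with $\square\phi=0$ in the liquid region for $t\ge t_0$. If $\phi\in\mathcal V$ is extended by zero below the floor, then $\square\phi$ acquires a measure on the floor with density
\[
g_\phi=s'\kappa\,\phi_Y|_{Z=0}.
\]
By \eqref{eq:symbol}, $g_\phi=O(|d|^{-7/8})$, and the marginal of $|\phi_Y|$ on $\Sigma$ is $O(|d|^{-3/8})$. By \eqref{eq:Lp}, the pair $\Theta\phi=(g_\phi,\phi_Y|_{t=T})$ belongs to the Hilbert space $\mathfrak X=L^2([t_0,T];\mathsf H)\oplus\mathsf H$.

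\emph{Step 1: $(g,0)$ lies in the closure of $\Theta\mathcal V_0$.} Let $\Lambda\in\mathfrak X^*$ vanish on $\Theta\mathcal V_0$. We must show that $\Lambda(g,0)=0$. For a source $\mathsf f$, put $U(\mathsf f)=\Lambda(\Theta\phi)$, where $\phi\in\mathcal V$ solves $\square\phi=\mathsf f$. This does not depend on the choice of $\phi$, and it is continuous in $\mathsf f$ by Lemma~\ref{lm:reflect}. On $\{Z>0\}$, $U$ is a distribution that vanishes for $t<t_0$ and in the interior of the frozen region. Also $\square U=0$, because $\Theta\chi=0$ for every test function $\chi$. We extend $U$ by zero to all earlier times.

By \eqref{eq:flat}, if a curve $(\sx(\tau),Z(\tau))$ satisfies
\begin{equation}\label{eq:timelike}
\dot Z<1-\sx^2-\tfrac14\dot\sx^2-3Z,
\end{equation}
then every nonzero covector that annihilates its tangent is noncharacteristic. Fix $(\sx_1,Z_1)$ with $0<3Z_1<1-\sx_1^2$. For small $\delta>0$, consider the following curve.
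\begin{itemize}
\item It rests at $(\sx_1,Z_1)$ until time $0$.
\item It then follows $\dot\sx=(1-\sx^2+2\delta)^{1/2}$ and $\dot Z=-3Z-2\delta$ until $\sx^2=1+\delta$. This takes time at most $\pi$, and $Z$ stays positive.
\item It then descends vertically at speed $10$, and stops inside the frozen region with $Z>0$.
\end{itemize}
The curve ends before time $4$. It satisfies \eqref{eq:timelike}, also after its corners are smoothed.

Thicken the curve to a thin tube, and translate the tube forward in time from the far past. At first it misses the support of $U$. Its end always lies in the frozen region. So a first contact with the support would occur on its lateral boundary, which is noncharacteristic. Holmgren's theorem \cite[Theorem~8.6.5]{Hor90} says that exterior normals to the support of a solution are characteristic, so no contact occurs. We conclude that $U=0$ on $\{0<3Z<1-\sx^2,\ \tau<\tau_+-4\}$.

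The floor is noncharacteristic. By Borel's lemma there is a smooth $\phi$, supported in a small neighborhood of the support of $g$, such that $\phi=0$ on the floor, $g_\phi=g$, and $\square\phi$ vanishes to infinite order on the floor. Then $\square\phi$ is a $C^\infty$ limit of sources supported where $U=0$. Hence $\Lambda(g,0)=\Lambda(\Theta\phi)=U(\square\phi)=0$.

\emph{Step 2: cutoffs.} Choose $\phi^0\in\mathcal V_0$ such that $(g_{\phi^0},\phi^0_Y)$ satisfies the first inequality in \eqref{eq:control} with $\epsilon/2$. Cut $\phi^0$ off near $|\sx|=M$, which changes it only in the frozen region. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
\[
\phi=\chi(Z/\delta')\,\chi(r/\delta)\,\phi^0,\qquad\tilde g=\chi(r/\delta)\,g_{\phi^0}.
\]
The support of $\phi$ is compact in $\{Y>\cF^0\}\subset\{Y>\cF\}$.

By \eqref{eq:symbol}, the cutoff in $r$ creates a source of size $O(\delta^{-19/4})$ on the liquid part of $\{r\le2\delta\}$. Its marginal is $O(\delta^{-7/4})$ on a set of length $O(\delta^2)$. So its norm is $O(\delta^{1/36})$, by \eqref{eq:Lp}. For fixed $\delta$, the source created by the cutoff in $Z$ converges in $\mathsf H$ to $\tilde g$ as $\delta'\to0$. Taking $\delta$ and then $\delta'$ small gives the first two inequalities in \eqref{eq:control}.

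Finally, $|\phi\phi_Y|\le Cr^{-9/2}$ in the liquid region, uniformly in the cutoffs. This is integrable, since $\{r\le\delta\}$ has area $O(\delta^5)$. The third inequality follows.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For a function $g$ on the lens, put $\Xi(g)=\int\Xi_t(g(\cdot,t))\,\rd t$. We identify $g$ with the integral over $t$ of its slices in $\mathsf H$.

\begin{lm}\label{lm:two}
Let $f\in C_c((-\ell(t_0),\ell(t_0)))$ and $g\in C_c^\infty(\Omega\cap\{t>t_0\})$. The pair $(\Xi_{t_0}(f),\Xi(g))$ converges with all moments to a centered Gaussian vector whose off-diagonal covariance is $\langle f,g\rangle$.
\end{lm}

\begin{proof}
Fix $\theta_0,\theta\in\R$, and take $\phi,\tilde g$ from Proposition~\ref{prop:control}. Apply Proposition~\ref{prop:dynamics} to $\theta_0f$, $\theta\tilde g$, and $\theta\phi$. By \eqref{eq:nocontact}, the right side of \eqref{eq:dynamics} tends to zero. On the support of $\phi$ we may replace $n^+$ by $n$. By Proposition~\ref{prop:trace} and \eqref{eq:lln},
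\[
\|\Xi_t(\tilde g)+\xi_t(\cK\phi)\|_2\to|\square\phi-\tilde g|_t,\qquad
\frac1{4N}\iint n\,(\phi^2)_{YY}\to\mathsf q(t):=-\frac12\iint\bar\rho\,\phi\phi_Y\quad\text{in }L^1,
\]
with bounds uniform in $t$. Since $|W_t|=1$, we obtain
\[
\limsup_{L\to\infty}\ \sup_{t_0\le t_1\le T}\Bigl|\E_LW_{t_1}-\E_LW_{t_0}-\theta^2\int_{t_0}^{t_1}\mathsf q\,\E_LW_t\,\rd t\Bigr|\le|\theta|\eta .
\]
Here $\int|\mathsf q|\le C_\epsilon$. At time $t_0$, Proposition~\ref{prop:trace} gives the limit of $\E_LW_{t_0}$. At time $T$, the first inequality in \eqref{eq:control} lets us drop $\xi_T(\phi_Y)$ and replace $\tilde g$ by $g$. Gronwall's inequality now gives
\begin{multline}\label{eq:final}
\limsup_{L\to\infty}\Bigl|\E_Le^{\ri\theta_0\Xi_{t_0}(f)+\ri\theta\Xi(g)}-\exp\Bigl\{-\frac12|\theta\phi_Y-\theta_0f|_{t_0}^2+\theta^2\int_{t_0}^T\mathsf q\,\rd t\Bigr\}\Bigr|\\
\le|\theta|\bigl(\epsilon+\eta e^{\theta^2C_\epsilon}\bigr).
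\end{multline}

We compute the cross term in the exponent. Let $G(t,p)=\int\sG(z_t(p),z(X',t_0))f(X')\,\rd X'$ in the liquid region, and let $G=0$ in the frozen region. For $t\ge t_0$ and $Y>\cF$ we have $G=\Im h(z_t(p))$, where $h$ is holomorphic on $|z|>R(t_0)$ and real on the real axis. Equation \eqref{eq:curve} gives $z_X=2wz_Y$ and $\partial_tz=-w^2z_Y$. These imply $\square\,h(z)=0$.

Near a point of the curve $Y=\cF^+$ other than a cusp, the root $z$ extends holomorphically to $\Im Y>0$. Its boundary values are continuous, and they are real on the frozen side. So $\square G=0$ holds in distributions on all of $\{Y>\cF,\ t>t_0\}$. Therefore $\frac{\rd}{\rd t}\iint G\phi_Y=\iint G\,\square\phi$. By \eqref{eq:control},
\[
\langle f,\phi_Y|_{t=t_0}\rangle=-\langle f,g\rangle+O(\epsilon+\eta).
\]

Now let $\epsilon\to0$ in \eqref{eq:final}, with $\eta=\epsilon e^{-C_\epsilon/\epsilon}$. The characteristic functions converge, and the limit is a pointwise limit of exponentials of real quadratic forms in $(\theta_0,\theta)$. The coefficient of $\theta_0\theta$ in these forms tends to $-\langle f,g\rangle$. The moment bounds in Proposition~\ref{prop:trace} give tightness and convergence of moments. So the limit is Gaussian with the stated covariance.
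\end{proof}

Let $g\in C_c^\infty(\Omega)$. By Lemma~\ref{lm:two}, $\Xi(g)$ has a centered Gaussian limit. To find its variance, write
\[
\E_L\Xi(g)^2=2\int\E_L\bigl[\Xi_t(g)\,\Xi(g\mathbf 1_{(t,1)})\bigr]\,\rd t .
\]
Smoothing the indicator over a time $\delta$ changes the integrand by $O(\delta)$, uniformly in $L$. Lemma~\ref{lm:two} and dominated convergence therefore give $\E_L\Xi(g)^2\to\langle g,g\rangle$.

Finally, let $t_j$ and $f_j$ be as in the theorem. Choose $g_j\in C_c^\infty(\Omega)$, supported just after time $t_j$, within distance $\epsilon$ of $f_j$ in $\mathsf H$. Proposition~\ref{prop:trace}, Lemma~\ref{lm:two}, and the preceding paragraph give
\[
\lim_{L\to\infty}\|\Xi_{t_j}(f_j)-\Xi(g_j)\|_2^2=\langle f_j-g_j,f_j-g_j\rangle\le\epsilon^2 .
\]
So every linear combination $\sum_j\theta_j\Xi_{t_j}(f_j)$ is approximated in $L^2$ by $\Xi(\sum_j\theta_jg_j)$. The latter has a centered Gaussian limit, whose variance is the squared norm of $\sum_j\theta_jg_j$ in $\mathsf H$. Letting $\epsilon\to0$ proves convergence in law. The moments converge by the bounds in Proposition~\ref{prop:trace}.\qed

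\end{document}
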